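\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Metric characterizations of superreflexivity in terms of finitely generated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} Ostrovskii proved that non-elementary word hyperbolic groups are test-spaces for superreflexivity. We show that no group, and no connected graph of bounded degree, of exponential growth admits a bilipschitz embedding into a superreflexive space. For graphs we find the optimal growth exponent and the optimal distortion bound. We also prove nonembeddability for groups with a branch quotient, and for groups which are left-orderable or of finite Assouad--Nagata dimension, unless they are virtually abelian. In particular, a group which embeds quasi-isometrically into a finite product of trees is a test-space exactly when it is not virtually abelian. Finally, bilipschitz embeddability into a Hilbert space passes to quotient groups. These results prove new cases of a conjecture of de Cornulier, Tessera, and Valette, which remains open only among groups of intermediate growth.
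\medskip

{\small\noindent{\bf Keywords:} bilipschitz embedding; binary tree; branch group; cocycle; growth of groups; superreflexivity}

\section{Introduction}

A Banach space is {\it superreflexive} if it can be renormed to be uniformly convex. The new norm can then be taken uniformly smooth as well \cite{Enf72}. Bourgain showed that this property can be read off from the metric alone. To state his result we write $T_n$ for the rooted binary tree of depth $n$. Throughout, Banach spaces are real, a graph is its vertex set with the shortest path metric, and a finitely generated group carries the word length $|\cdot|$ of a finite symmetric generating set $S$.

\begin{theorem}[\cite{Bou86}]\label{T:Bourgain}
The trees $T_n$ embed into a Banach space $X$ with uniformly bounded distortions exactly when $X$ is nonsuperreflexive.
\end{theorem}

\begin{definition}
A metric space is a {\it test-space} for superreflexivity if the Banach spaces containing a bilipschitz copy of it are precisely the nonsuperreflexive ones.
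\end{definition}

Our starting point is the following theorem of Ostrovskii, which finds test-spaces among groups.

\begin{theorem}[\cite{Ost14}]\label{T:Ost}
Let $G$ be a word hyperbolic group.

{\rm (a)} Every nonsuperreflexive space contains a bilipschitz copy of $G$.

{\rm (b)} If $G$ is not virtually cyclic, then no superreflexive space does.
\end{theorem}

Hyperbolicity is not expected to matter in (b). We call a finitely generated group {\it embeddable} if it admits a bilipschitz embedding into some superreflexive space. Virtually abelian groups are embeddable, so the best possible form of (b) is the following.

\begin{conjecture}\label{C:CTV}
Every embeddable group is virtually abelian.
\end{conjecture}

For embeddings into a Hilbert space this is the conjecture of de Cornulier, Tessera, and Valette \cite{CTV07}; see \cite{Kra25} for a recent discussion. Conjecture \ref{C:CTV} is known for nonamenable groups by Benjamini and Schramm \cite{BS97}, for solvable groups of exponential growth by de Cornulier and Tessera \cite{CT08}, and for groups of polynomial growth (see \cite{Ryo22} and the references there). The Hilbert space case is also known for groups with Shalom's property $H_{FD}$ \cite{CTV07}, for groups with nonconstant bounded harmonic functions \cite{LNP09}, and whenever the random walk escapes faster than $\sqrt n$ \cite{NP08}. The last class contains the first Grigorchuk group \cite{Ers05}.

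For a connected graph $M$ of bounded degree, let $v_M(r)$ be the largest cardinality of a ball of radius $r$. We say that $M$ has {\it nearly exponential growth} if no estimate $v_M(r)\le\exp(Cr^\alpha)$ with $\alpha<1$ holds. Our main result is:

\begin{theorem}\label{T:Main}
Let $G$ be a finitely generated group which is not virtually abelian. Suppose that one of the following holds.
\begin{itemize}
\item[{\rm (a)}] $G$ has exponential, or nearly exponential, growth.
\item[{\rm (b)}] $G$ has finite Assouad--Nagata dimension.
\item[{\rm (c)}] $G$ is left-orderable, or each infinite finitely generated normal subgroup of $G$ has a finite index subgroup which maps onto $\Z$.
\item[{\rm (d)}] A finite index subgroup of $G$ maps onto a branch group.
\end{itemize}
Then every Banach space containing a bilipschitz copy of $G$ is nonsuperreflexive.
\end{theorem}

Each of (a) and (b) contains Theorem \ref{T:Ost}(b). To our knowledge (a), (c), and (d) are new even for Hilbert spaces, while the Hilbert space case of (b) can be obtained from \cite{Now07,EO18,CTV07}. We prove (a) in Section \ref{S:Trees}, (b) in Section \ref{S:Nagata}, and (c) and (d) in Section \ref{S:Branch}. The definitions are recalled there.

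Word hyperbolic groups embed quasi-isometrically into finite products of trees \cite{BDS07}, and this is the property behind Theorem \ref{T:Ost}(a). Among groups with this property we determine all test-spaces.

\begin{corollary}\label{C:Test}
A finitely generated group which admits a quasi-isometric embedding into a finite product of trees is a test-space for superreflexivity if and only if it is not virtually abelian.
\end{corollary}

\subsection{Growth and binary trees}

The proofs in \cite{BS97,CT08,Ost14} find an infinite binary tree in the group. Whether every group of exponential growth contains even an injective Lipschitz image of this tree is a long-standing question of Rosenblatt, see \cite{BE17}. We avoid this question by looking only for finite trees, each at its own scale.

\begin{theorem}\label{T:Trees}
{\rm (a)} For every $n\ge1$ and $\ep>0$ there are $\alpha<1$ and $C<\infty$ with the following property. If $M$ is a connected graph with degrees at most $\Delta$, then either $T_n$ embeds into $M$ with distortion at most $2+\ep$, or
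\[\log v_M(r)\le Cr^\alpha\log(\Delta+1)\quad\text{for all }r\ge1.\]

{\rm (b)} For every $\alpha<1$ there is a tree $M$ with degrees at most $3$ which admits a bilipschitz embedding into $\ell_2$ and satisfies $v_M(r)\ge\exp(cr^\alpha)$ for some $c>0$ and all $r\ge1$.
\end{theorem}

Thus $1$ is the exact growth exponent at which graphs are forced out of superreflexive spaces. For exponential growth we also get a quantitative statement.

\begin{theorem}\label{T:Dist}
Let $M$ be a connected graph of bounded degree and exponential growth, and let $X$ have modulus of convexity of power type $p$. There is $c>0$ such that for each $r\ge2$ some ball of radius $r$ in $M$ needs distortion at least $c(\log r)^{1/p}$ to embed into $X$.
\end{theorem}

Lee, Naor, and Peres \cite{LNP09} obtained such a bound for groups with nonconstant bounded harmonic functions. The order $(\log r)^{1/p}$ is attained by regular trees in $L_p$, $p\ge2$; see \cite{Bou86,LNP09}. We prove Theorems \ref{T:Trees} and \ref{T:Dist} in Sections \ref{S:Trees} and \ref{S:Dist}.

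\subsection{Quotient groups}

Parts (c) and (d) of Theorem \ref{T:Main} rest on Lemma \ref{L:Main}, which transfers information from an embeddable group to its quotients. The lemma also has the following consequence, proved in Section \ref{S:Quot}.

\begin{theorem}\label{T:Quot}
Let $N$ be a normal subgroup of a finitely generated group $G$.

{\rm (a)} If $G$ admits a bilipschitz embedding into a Hilbert space, then so does $G/N$.

{\rm (b)} If $G$ is embeddable and $N$ is finitely generated, then $G/N$ is embeddable.
\end{theorem}

\subsection{The remaining case of the conjecture}

We do not prove Conjecture \ref{C:CTV} in full. A counterexample must have intermediate growth, bounded by $\exp(Cr^\alpha)$ with $\alpha<1$, and must fail (b), (c), and (d) of Theorem \ref{T:Main}. If a counterexample $G$ embeds into a Hilbert space, two more things can be said.

First, the simple random walk $Z_n$ on $G$ satisfies $\E|Z_n|=O(\sqrt n)$, by \cite{NP08} and Lemma \ref{L:Equiv} below. Its entropy is therefore at most $\log(n+1)+C\E|Z_n|^\alpha=O(n^{\alpha/2})$, and the exponent here is strictly less than $1/2$.

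Second, suppose that no finite index subgroup of $G$ maps onto $\Z$. A just-infinite group is either a branch group or virtually a finite power of a simple or hereditarily just-infinite group \cite{Gri00}. Applying this to a just-infinite quotient of $G$, and using Theorems \ref{T:Main}(d) and \ref{T:Quot}(a), we get a counterexample which is simple or hereditarily just-infinite.

\section{Graphs of nearly exponential growth contain binary trees}\label{S:Trees}

In this section we prove Theorem \ref{T:Trees} and deduce Theorem \ref{T:Main}(a). The pruning step below is an elementary relative of the Ramsey theorems for trees in \cite{FW03}. We write $u\wedge w$ for the last common ancestor of two vertices of a rooted tree.

\begin{lemma}\label{L:Tree}
Let $K\ge2$, $\delta=1/(2K)$, and $V\ge V_0:=16^{K+1}(2K)^{2K}$. Let $\Gamma$ be a connected graph in which each ball of radius $1$ has at most $V$ vertices and some ball of radius $K$ has at least $V^{K-\delta}$ vertices. Then there is a $1$-Lipschitz map $\varphi:T_K\to\Gamma$ such that
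\[d(\varphi(u),\varphi(w))\ge d(u,u\wedge w)\quad\text{for all }u,w\in T_K.\]
\end{lemma}

\begin{proof}
Let $o$ be the center of the large ball. For each vertex at distance $j\in[1,K]$ from $o$ we choose a neighbor at distance $j-1$ as its parent. Balls of radius $j$ have at most $V^j$ vertices. So level $K$ of the resulting tree has at least $V^{K-\delta}-V^{K-1}>V^{K-\delta}/2$ vertices.

Put $W=V^{1-\delta}/(2K)$. We call all vertices of level $K$ {\it good}, and call a vertex of an earlier level good if it has at least $W$ good children. A vertex of level $K-j$ which is not good has at most $jWV^{j-1}$ descendants on level $K$. Indeed, its good children contribute at most $WV^{j-1}$, and by induction the others contribute at most $V\cdot(j-1)WV^{j-2}$. Since $KWV^{K-1}=V^{K-\delta}/2$, the root $o$ is good.

We define $\varphi$ at random. The root of $T_K$ goes to $o$. Once $\varphi(z)$ is chosen, the two children of $z$ go to independent uniformly chosen good children of $\varphi(z)$.

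Let $i=d(u,u\wedge w)\ge1$. Given $\varphi(u\wedge w)$, the vertices $\varphi(u)$ and $\varphi(w)$ are independent. Also, $\varphi(u)$ takes each value with probability at most $W^{-i}$, because a vertex determines its ancestors. Hence
\[\mathbb{P}\big(d(\varphi(u),\varphi(w))\le i-1\big)\le V^{i-1}W^{-i}=(2K)^iV^{\delta i-1}\le(2K)^KV^{-1/2}\le4^{-K-1}.\]
There are fewer than $4^{K+1}$ pairs $(u,w)$, so some choice of $\varphi$ works for all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Trees}]
(a) Choose $m\ge2$ with $2m/(m-1)\le2+\ep$ and put $K=mn$. We regard vertices of binary trees as strings, and map $T_n$ into $T_K$ by repeating each symbol $m$ times.

Suppose that for some $r\in\mathbb{N}$ we have $v_M(r)\ge V_0$ and $v_M(Kr)\ge v_M(r)^{K-\delta}$. Join any two vertices of $M$ at distance at most $r$. The new graph $\Gamma$ has the metric $\lceil d_M/r\rceil$, and Lemma \ref{L:Tree} applies to it with $V=v_M(r)$. Consider two distinct vertices of $T_n$, at distances $i\ge j$ from their last common ancestor. The distance in $M$ between their images is at most $mr(i+j)$ and at least
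\[(mi-1)r\ge(m-1)r(i+j)/2.\]
So $T_n$ embeds into $M$ with distortion at most $2+\ep$.

If there is no such $r$, then, since $v_M(Kr)\le v_M(r)^K$, the numbers $a_j=\log v_M(K^j)$ satisfy
\[a_{j+1}\le\max\{(K-\delta)a_j,\ K\log V_0\}.\]
Thus $a_j\le(K-\delta)^j\max\{\log(\Delta+1),K\log V_0\}$. This gives the required estimate with $\alpha=\log_K(K-\delta)$.
\medskip

(b) We use the edge coloring method described in \cite{LNP09}. Choose $K\ge3$ with $\log_K(K-1)\ge\alpha$. In the rooted tree $M$, let a vertex have one child if the base $K$ expansion of its depth contains the digit $K-1$, and two children otherwise. Level $K^j$ has $2^{(K-1)^j}$ vertices, which gives the growth estimate.

Cut $M$ at its branching vertices into descending paths. Assign orthonormal vectors to these paths, and give each edge the vector of its path. Map each vertex to the sum of the vectors of the edges joining it to the root. This map is $1$-Lipschitz.

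A geodesic of length $\ell\ge1$ consists of at most two monotone parts, and they use different vectors. Let $\ell'\ge\ell/2$ be the length of the longer part. If $2K^j\le\ell'<2K^{j+1}$ with $j\ge1$, this part crosses a range of depths $[aK^j,(a+1)K^j]$, and the last $K^{j-1}$ edges in this range have the same vector. So the images of the ends are at distance at least $K^{j-1}\ge\ell/(4K^2)$. If $\ell'<2K$, they are at distance at least $1\ge\ell/(4K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main}(a)]
Let $G$ embed with distortion $D$ into a superreflexive space $X$. By Theorem \ref{T:Bourgain}, some $T_n$ has no embedding into $X$ with distortion at most $3D$. Then it has no embedding into $G$ with distortion at most $3$. By Theorem \ref{T:Trees}(a), the growth of $G$ is not nearly exponential.
\end{proof}

\section{Distortion of balls in graphs of exponential growth}\label{S:Dist}

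\begin{proof}[Proof of Theorem \ref{T:Dist}]
We use the Markov $p$-convexity of $X$ \cite{LNP09}. It says that there is $\Pi<\infty$ such that for every Markov chain $(Z_t)$, every map $F$ from its state space to $X$, and every $R=2^m$,
\begin{equation}\label{E:Markov}
\sum_{k=0}^m\sum_{t=1}^{R}\frac{\E\|F(Z_t)-F(\widetilde Z_t(t-2^k))\|^p}{2^{kp}}\le\Pi^p\sum_{t=1}^R\E\|F(Z_t)-F(Z_{t-1})\|^p.
\end{equation}
Here $\widetilde Z_t(s)$ agrees with $Z_t$ up to time $s$ and then evolves independently.

It suffices to treat large radii $R=2^m$. Since $v_M$ is submultiplicative, there is $\tau>0$ with $v_M(R)\ge e^{\tau R}$ for all $R$. Take a ball of radius $R$ with at least $e^{\tau R}$ vertices, and choose parents in it as in Lemma \ref{L:Tree}. Let $Z_t$ move from the center along this tree to a uniformly chosen vertex of the ball, and then stay there. For $s\le t$, the vertex $Z_s$ is a function of $Z_t$. So $(t,Z_t)$ is a Markov chain.

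Let $\Delta$ bound the degrees and put $L=\log(2\Delta+2)$. The entropies $H_t=H(Z_t)$ satisfy $H_0=0$, $H_R\ge\tau R$, and $0\le H_{t+1}-H_t\le L$.

For each vertex $y$ we have $\sum_xe^{-Ld(x,y)}\le2$. By Jensen's inequality, every finitely supported random vertex $Z$ therefore satisfies $H(Z)\le L\,\E d(Z,y)+\log2$. We apply this conditionally on $Z_s$ and $\widetilde Z_t(s)$ and get
\[H_t-H_s=H(Z_t\mid Z_s)\le L\,\E d(Z_t,\widetilde Z_t(s))+\log2.\]

Let $\ell=2^k$ satisfy $4\log2/\tau\le\ell\le\tau R/(4L)$. Then
\[\sum_{t=\ell}^R(H_t-H_{t-\ell})=\sum_{i=0}^{\ell-1}(H_{R-i}-H_i)\ge\ell(\tau R-2\ell L)\ge\frac{\ell\tau R}2,\]
and so
\[\sum_{t=\ell}^R\frac{\E d(Z_t,\widetilde Z_t(t-\ell))}{\ell}\ge\frac{\tau R}{4L}.\]
Suppose that $d(x,y)\le\|F(x)-F(y)\|\le Dd(x,y)$ on the ball. By convexity, each such $k$ contributes at least $R(\tau/4L)^p$ to the left side of \eqref{E:Markov}. There are $m-O(1)$ such $k$, and the right side is at most $\Pi^pD^pR$. Hence $D\ge cm^{1/p}$.
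\end{proof}

\section{Embeddability of quotient groups}\label{S:Quot}

In this section we prove Theorem \ref{T:Quot}. We begin with standard facts which are also used in the later sections.

We call a Banach space {\it regular} if it is uniformly convex and uniformly smooth. Subspaces, quotients, and duals of regular spaces are regular. By a {\it cocycle} of $G$ we mean a map $b$ from $G$ to a regular space $X$ such that
\[b(gh)=b(g)+\pi(g)b(h),\]
where $\pi$ is a representation of $G$ by linear isometries of $X$. Then $\|b(g)-b(h)\|=\|b(g^{-1}h)\|$, and $b(g)$ is a sum of $|g|$ vectors of the form $\pi(x)b(s)$ with $x\in G$, $s\in S$.

A cocycle is {\it sublinear} if $\max_{|g|\le t}\|b(g)\|=o(t)$. This holds if, for every $\ep>0$, it is the sum of a bounded cocycle and a cocycle of norm at most $\ep$ on $S$.

Let $H$ be a subgroup of $G$. By the Alaoglu--Birkhoff ergodic theorem \cite{AB40}, $X$ is the direct sum of the space of $H$-fixed vectors and the closed span of all vectors $\pi(h)x-x$, $h\in H$. Moreover, the projection $P_H$ onto the first summand is a strong limit of convex combinations of the operators $\pi(h)$, $h\in H$. It follows that:
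\begin{itemize}
\item $\|P_H\|\le1$ and $\pi(g)P_H\pi(g)^{-1}=P_{gHg^{-1}}$;
\item $P_HP_{H'}=P_{H'}P_H=P_H$ if $H'\subset H$;
\item $P_Hb$ is a homomorphism on $H$.
\end{itemize}

If $\mathcal H$ is a downward directed family of normal subgroups, the projections $P_H$, $H\in\mathcal H$, converge strongly to a projection $P_{\mathcal H}$. It commutes with $\pi(G)$ and satisfies $P_HP_{\mathcal H}=P_H$. To see the convergence, let $y$ be a weak cluster point of the net $(P_Hx)$. Then $P_Hy=P_Hx$ for all $H\in\mathcal H$, and $y$ lies in the closure of the union of the ranges, so $P_Hy\to y$.

The next lemma is Gromov's averaging argument, see \cite{CTV07,NP11}.

\begin{lemma}\label{L:Equiv}
An embeddable group $G$ is amenable and has a cocycle with
\begin{equation}\label{E:Bilip}
|g|\le\|b(g)\|\le D|g|\quad\text{for all }g\in G.
\end{equation}
If $G$ embeds into a Hilbert space, $b$ can be taken with values in a Hilbert space.
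\end{lemma}

\begin{proof}
By Section \ref{S:Trees}, $G$ has subexponential growth, so it has a right-invariant mean $\mathfrak m$. Let $F$ be a noncontracting $D$-Lipschitz map of $G$ into a regular space $X_0$. On bounded functions $u:G\to X_0$ consider the seminorm $(\mathfrak m_x\|u(x)\|^2)^{1/2}$, and let $X$ be the associated Banach space. The mean is a weak$^*$ limit of finitely supported probability measures. So $X$ inherits uniform convexity and uniform smoothness from $\ell_2(X_0)$, and also the parallelogram law if $X_0$ satisfies it. Put $(\pi(g)u)(x)=u(xg)$ and $b(g)(x)=F(xg)-F(x)$.
\end{proof}

Let $b:G\to X$ be a cocycle and $N$ a normal subgroup. Let $Y$ be the closed span of the vectors $b(k)$ and $\pi(k)x-x$, where $k\in N$ and $x\in X$. This subspace is $G$-invariant, since $\pi(g)b(k)=b(k')+\pi(k')b(g)-b(g)$ for $k'=gkg^{-1}$. Put
\[q(g)=\inf_{k\in N}\|b(kg)\|,\qquad p(g)=\dist(b(g),Y).\]
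Then $q(gh)\le q(g)+q(h)$. Also $p\le q$, because $b(kg)-b(g)\in Y$. Our main lemma is an asymptotic inequality in the opposite direction. Its proof combines subadditivity with norming functionals, in the spirit of \cite{KN81}.

\begin{lemma}\label{L:Main}
For every finite set $F\subset G$, uniformly in $x_1,\dots,x_n\in F$,
\[q(x_1\cdots x_n)\le\sum_{j=1}^np(x_j)+o(n).\]
\end{lemma}

\begin{proof}
Let $\Lambda=\max_{x\in F}\|b(x)\|$. For a word $w=(x_1,\dots,x_n)$ in $F$ put
\[\sigma(w)=\sum_jp(x_j),\qquad e(w)=q(x_1\cdots x_n)-\sigma(w).\]
The function $e$ is subadditive under concatenation. So its maxima $e_n$ over words of length $n$ satisfy $e_n/n\to\lambda:=\inf_ne_n/n$. Suppose that $\lambda>0$.

Choose $m=m(n)$ with $m/n\to\infty$ so slowly that $e_m=\lambda m+o(n)$. Take a word $w=w_1w_2w_3$ with parts of lengths $m,n,m$ and with $e(w)\ge\lambda(2m+n)$. Let $g_i$ be the product of the letters of $w_i$. For $i=1,3$ we have
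\[q(g_i)\ge e(w_i)\ge e(w)-e_m-e_n\ge\lambda m-o(n).\]
Moreover,
\[q(g_1g_2g_3)-q(g_1)-q(g_3)-\sigma(w_2)=e(w)-e(w_1)-e(w_3)\ge\lambda n-o(n).\]

For $i=1,3$ choose $h_i\in Ng_i$ with $\|b(h_i)\|\le q(g_i)+1$. Put $u=\pi(h_1)^{-1}b(h_1)$ and $v=b(h_3)$, so that $\|u\|/n\to\infty$ and $\|v\|/n\to\infty$. For large $n$ and {\it every} $h\in Ng_2$ we get
\begin{equation}\label{E:Straight}
\|u+b(h)+\pi(h)v\|=\|b(h_1hh_3)\|\ge\|u\|+\|v\|+\sigma(w_2)+\lambda n/2.
\end{equation}
Let $f$, $f'$, and $\phi_h$ be the norm one functionals which norm $u$, $v$, and $u+b(h)+\pi(h)v$, respectively. By \eqref{E:Straight},
\begin{gather*}
\phi_h(u)\ge\|u\|-\|b(h)\|,\qquad\phi_h(\pi(h)v)\ge\|v\|-\|b(h)\|,\\
\phi_h(b(h))\ge\sigma(w_2)+\lambda n/2.
\end{gather*}
Fix a constant $C$, and consider those $h\in Ng_2$ for which $\|b(h)\|\le Cn$. Since $X^*$ is uniformly convex, the first two inequalities give $\|\phi_h-f\|\to0$ and $\|\phi_h\pi(h)-f'\|\to0$. Thus, uniformly in these $h$,
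\begin{equation}\label{E:Rigid}
\|f\pi(h)-f'\|=o(1),\qquad f(b(h))\ge\sigma(w_2)+\lambda n/2-o(n).
\end{equation}

Now we insert elements of $N$ into the word $w_2=(x_1,\dots,x_n)$. For $0\le j\le n$ put $y_j=x_1\cdots x_j$, $z_j=x_{j+1}\cdots x_n$, and $f_j=f\pi(y_j)$. If $k\in N$ and $\|b(k)\|\le Cn$, then $h=y_jkz_j$ lies in $Ng_2$ and $\|b(h)\|\le(C+\Lambda)n$. Also
\[f(b(h))-f(b(g_2))=f_j(b(k))+(f_j\pi(k)-f_j)(b(z_j)).\]
We apply \eqref{E:Rigid} to both $h$ and $g_2$, and use $f(b(g_2))\le\Lambda n$. This gives, uniformly in $j$ and in these $k$,
\begin{equation}\label{E:Inv}
\|f_j\pi(k)-f_j\|=o(1),\qquad f_j(b(k))\ge-\Lambda n-o(n).
\end{equation}

Fix $k\in N$ and $t\in\mathbb{N}$. We may apply \eqref{E:Inv} to all powers $k^i$ with $0\le i\le tn$. Since $b(k^{tn})=\sum_{i<tn}\pi(k^i)b(k)$, we get $f_j(b(k))\ge-\Lambda/t-o(1)$. The same holds for $k^{-1}$, and
\[f_j(b(k^{-1}))=-f_j(\pi(k^{-1})b(k))=-f_j(b(k))+o(1).\]
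As $t$ is arbitrary, $\max_j|f_j(b(k))|\to0$. Together with the first part of \eqref{E:Inv}, this shows that $\max_j|f_j(y)|\to0$ for each $y\in Y$. Since $F$ is finite, we conclude that
\[f(b(g_2))=\sum_{j=1}^nf_{j-1}(b(x_j))\le\sigma(w_2)+o(n).\]
This contradicts \eqref{E:Rigid} for $h=g_2$.
\end{proof}

If $b$ satisfies \eqref{E:Bilip}, then the word length of $gN$ in $Q=G/N$ is at most $q(g)$. The cocycle $b$ induces a cocycle $\beta:Q\to X/Y$ with $\|\beta(gN)\|=p(g)$. By Lemma \ref{L:Main}, for every finite $F\subset Q$,
\begin{equation}\label{E:Dom}
|x_1\cdots x_n|\le\sum_{j=1}^n\|\beta(x_j)\|+o(n)\quad\text{uniformly in }x_1,\dots,x_n\in F.
\end{equation}
This inequality holds for all quotients of embeddable groups, and we use it in Section \ref{S:Branch}.

\begin{proof}[Proof of Theorem \ref{T:Quot}]
Take $b$ from Lemma \ref{L:Equiv}. We first find a bounded projection $E$ of $X$ onto $Y$ which commutes with $\pi(G)$. In case (a) we take the orthogonal projection.

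In case (b) we have $Y=\ker P_N\oplus Y_0$, where $Y_0=P_NY$ is spanned by the image of the homomorphism $P_Nb|_N$. So $Y_0$ is finite-dimensional and $G$-invariant. Take a bounded projection $E_0$ of $X$ onto $Y_0$, and let $E_1$ be the average of $\pi(g)E_0\pi(g)^{-1}$ with respect to a left-invariant mean. Then $E=I-P_N+E_1P_N$ is as required.

The cocycle $Eb$ agrees with $b$ on $N$, so it defines the same subspace $Y$, and it takes its values in $Y$. By Lemma \ref{L:Main}, $\inf_{k\in N}\|Eb(kg)\|=o(|g|)$. The cocycle $b'=(I-E)b$ is constant on cosets of $N$. Taking $g$ to be shortest in its coset, we get
\[|gN|\le q(g)\le\|b'(g)\|+o(|gN|),\qquad\|b'(g)\|\le D\|I-E\|\,|gN|.\]
So $\|b'(g)\|\ge|gN|/2$ for all but finitely many cosets. It follows that $gN\mapsto(b'(g),\delta_{gN})$ is a bilipschitz embedding of $G/N$ into $X\oplus_2\ell_2(G/N)$.
\end{proof}

We close the section with two known facts (compare \cite{ANT13,Ryo22}), and include their short proofs.

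\begin{lemma}\label{L:Commute}
Let $b$ be a cocycle of $G$. Let $A$ and $B$ be subgroups which commute elementwise, with $A$ finitely generated. Then $(I-P_B)b$ is sublinear as a cocycle of $A$.
\end{lemma}

\begin{proof}
For $x\in A$ and $k\in B$, the equality $b(kx)=b(xk)$ reads
\begin{equation}\label{E:Commute}
(I-\pi(k))b(x)=(I-\pi(x))b(k).
\end{equation}
So if $U$ is a convex combination of operators from $\pi(B)$, the cocycle $(I-U)b$ of $A$ is bounded. The cocycle $(U-P_B)b$ can be made arbitrarily small on the generators of $A$.
\end{proof}

\begin{lemma}\label{L:Nilp}
An embeddable virtually nilpotent group is virtually abelian.
\end{lemma}

\begin{proof}
We pass to a torsion-free nilpotent subgroup $G$ of finite index and take $b$ as in \eqref{E:Bilip}. If $G$ is not abelian, $[G,G]$ contains a central element $z$ of infinite order. By \eqref{E:Commute}, the vector $P_{\langle z\rangle}b(z)$ is $G$-fixed. So it equals $P_Gb(z)$, which is $0$ because $P_Gb$ is a homomorphism. Lemma \ref{L:Commute} now gives $\|b(z^n)\|=o(|z^n|)$, contrary to \eqref{E:Bilip}.
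\end{proof}

\section{Groups of finite Assouad--Nagata dimension and test-spaces}\label{S:Nagata}

A group has {\it finite Assouad--Nagata dimension} if there are $d\in\mathbb{N}$ and $C_0\ge1$ with the following property. For each $r\ge1$ the group can be partitioned into {\it clusters} of diameter at most $C_0r$, colored with $d$ colors, so that different clusters of one color are more than $r$ apart. The idea of the next lemma, that weak mixing forces random paths to leave balls, comes from \cite{EO18}.

\begin{lemma}\label{L:Mixing}
Let $G$ be an amenable group of finite Assouad--Nagata dimension and $b$ a cocycle of $G$. If $\pi(a_n)\to0$ in the weak operator topology for some sequence $a_n\in G$, then $b$ is sublinear.
\end{lemma}

\begin{proof}
Put $\mu(t)=\max_{|g|\le t}\|b(g)\|$ and suppose that $\lambda=\lim\mu(t)/t=\inf\mu(t)/t$ is positive. By the {\it direction} of a vector $y\ne0$ we mean $y/\|y\|$.

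\begin{claim}\label{C:Line}
For each $\ep>0$ there is a finite set $\Xi$ of unit vectors with the following property. For arbitrarily large $\rho$ there are $\gamma_0,\dots,\gamma_d\in G$ and $\xi_0,\dots,\xi_d\in\Xi$ such that, for $i\ne j$,
\[|\gamma_i^{-1}\gamma_j|\le(2d+1)\rho,\qquad\|b(\gamma_j)-b(\gamma_i)\|\ge\lambda\rho/2,\]
and the direction of $b(\gamma_j)-b(\gamma_i)$ is within $\ep$ of one of the vectors $\pm\pi(\gamma_i)\xi_i$.
\end{claim}

To prove the claim, take a small $\eta>0$ and $t\in\mathbb{N}$ with $\mu(t)\le(\lambda+\eta)t$. Let $\Xi$ consist of the directions of the nonzero vectors $b(x)$ with $|x|\le t$. Let $\rho=nt$ and $m=(2d+1)n$. There are $x_1,\dots,x_m$ of length at most $t$ and a norm one functional $f$ with $f(b(x_1\cdots x_m))\ge\lambda mt$.

Put $y_k=\pi(x_1\cdots x_{k-1})b(x_k)$. The numbers $(\lambda+\eta)t-f(y_k)$ are nonnegative and their sum is at most $\eta mt$. So the average of $f(y_k)$ over any $n$ or more indices is at least $(\lambda-2d\eta)t$. For $0\le i\le d$ choose $k_i\in(2in,(2i+1)n]$ with $f(y_{k_i})\ge(\lambda-2d\eta)t$. Let $\gamma_i=x_1\cdots x_{k_i-1}$, and let $\xi_i$ be the direction of $b(x_{k_i})$.

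Each of the vectors $y=y_{k_i}$ and $y=(b(\gamma_j)-b(\gamma_i))/(k_j-k_i)$ satisfies
\[(\lambda-2d\eta)t\le f(y)\le\|y\|\le(\lambda+\eta)t.\]
If $\eta$ is small enough, uniform convexity shows that all their directions are within $\ep$ of each other, and the claim follows.
\medskip

Put $\kappa=\lambda/(4C_0(2d+2)\mu(1))$, and let $c>0$ be the value at $\kappa$ of the modulus of convexity of $X$. Suppose that $\|z+y\|\le\|z\|$, $\|y\|\ge\kappa\|z\|$, and a norm one functional $f$ norms $z$. Then $\|z+y/2\|\le(1-c)\|z\|$, and so
\begin{equation}\label{E:Down}
f(y)\le-2c\|z\|\le-c\|y\|.
\end{equation}

Take $\Xi$ from Claim \ref{C:Line} with $\ep=c/4$. The functions $f\mapsto\sum_{\xi\in\Xi}|f(\pi(a_n)\xi)|$ are continuous on the weakly compact unit ball of $X^*$. They are uniformly bounded and tend to $0$ pointwise, hence weakly. By Mazur's theorem there is a finitely supported probability measure $\nu$ on $G$ such that
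\begin{equation}\label{E:Mix}
\sum_a\nu(a)|f(\pi(a)\xi)|\le\frac c{4(d+1)}\quad\text{whenever }\xi\in\Xi,\ \|f\|\le1.
\end{equation}

Now take $\rho$ in Claim \ref{C:Line} much larger than the lengths of the elements in the support of $\nu$. Consider the clusters for $r=(2d+2)\rho$ and choose a point in each of them. For $g\in G$, let $o(g)$ be the chosen point of its cluster, and let $f_g$ be a norm one functional norming $b(g)-b(o(g))$.

Let $x\in G$ and let $a$ be in the support of $\nu$. The $d+1$ points $g_i=x\gamma_ia^{-1}$ are within distance $r$ of each other, so two of them, $g_i$ and $g_j$, lie in one cluster. We order them so that $z=b(g_i)-b(o(g_i))$ and $y=b(g_j)-b(g_i)$ satisfy $\|z+y\|\le\|z\|$.

The vector $y$ differs from $\pi(x)(b(\gamma_j)-b(\gamma_i))$ by at most $2\|b(a)\|$. Since $\rho$ is large, $\|y\|\ge\lambda\rho/4\ge\kappa\|z\|$, and the direction of $y$ is within $c/2$ of one of $\pm\pi(x\gamma_i)\xi_i=\pm\pi(g_ia)\xi_i$. By \eqref{E:Down}, $|f_{g_i}(\pi(g_ia)\xi_i)|\ge c/2$. So for all $x$ and $a$ as above,
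\[\sum_{i=0}^d\big|f_{x\gamma_ia^{-1}}\big(\pi(x\gamma_ia^{-1})\pi(a)\xi_i\big)\big|\ge c/2.\]
Applying a right-invariant mean in $x$, we get $\sum_i\mathfrak m_x|f_x(\pi(x)\pi(a)\xi_i)|\ge c/2$. But by \eqref{E:Mix}, the $\nu$-average of the left side over $a$ is at most $c/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main}(b)]
Suppose that $G$ is embeddable and take $b$ from Lemma \ref{L:Equiv}. We may assume that $X$ is the closed span of $b(G)$, so that it is separable. By the Jacobs--de Leeuw--Glicksberg theorem \cite{LG61}, the weak operator closure of $\pi(G)$ contains a projection $P$ which commutes with $\pi(G)$ and whose range consists of the vectors with precompact orbits. By separability, $P$ is the weak limit of a sequence $\pi(a_n)$. Lemma \ref{L:Mixing}, applied in $\ker P$, shows that $(I-P)b$ is sublinear. Hence $\|Pb(g)\|\ge|g|/2$ when $|g|$ is large.

The closed absolutely convex hull $\mathcal K$ of $\{\pi(g)Pb(s):g\in G,\ s\in S\}$ is compact, and $Pb(g)\in|g|\mathcal K$. For large $r$, the map $Pb/r$ takes an $r$-separated subset of the ball $\{|g|\le2r\}$ to a $\frac12$-separated subset of $2\mathcal K$. Such subsets have bounded cardinality. So $v_G(2r)\le Cv_G(r)$, and $G$ has polynomial growth. By Gromov's theorem \cite{Gro81} and Lemma \ref{L:Nilp}, $G$ is virtually abelian.
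\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Test}]
Virtually abelian groups embed into $\ell_2$, so they are not test-spaces. Trees have finite Assouad--Nagata dimension, and this property passes to finite products and to groups quasi-isometrically embedded into them. By Theorem \ref{T:Main}(b), it remains to embed our group $G$ into an arbitrary nonsuperreflexive space $X$.

This is done as in \cite{Ost14}, where it is shown that every finite product of infinite binary trees admits a bilipschitz embedding into $X$. Any finite tree embeds into the binary tree with distortion at most $2$, at every sufficiently large scale. So the finite subsets of a given finite product of trees embed into $X$ with uniformly bounded distortions. The image of $G$ in this product is locally finite, and therefore it admits a bilipschitz embedding into $X$ by \cite{Ost12}. Finally, by \cite{Ost14}, a locally finite uniformly discrete space which embeds quasi-isometrically into an infinite-dimensional Banach space also admits a bilipschitz embedding into it.
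\end{proof}

\section{Left-orderable groups and groups with branch quotients}\label{S:Branch}

In this section we prove parts (c) and (d) of Theorem \ref{T:Main}. Both use the following bound.

\begin{lemma}\label{L:Rank}
If $G$ is embeddable, then the abelianizations of its finite index subgroups have uniformly bounded torsion-free ranks.
\end{lemma}

\begin{proof}
Take $b$ from Lemma \ref{L:Equiv}, and let $\mathcal H$ be the family of finite index normal subgroups. Each vector $P_{\mathcal H}b(s)$ is a limit of vectors with finite orbits. So the closed absolutely convex hull $\mathcal K$ of $\{\pi(g)P_{\mathcal H}b(s):g\in G,\ s\in S\}$ is compact. We have $P_Hb(g)\in|g|P_H\mathcal K$ for all $H\in\mathcal H$ and $g\in G$.

The rank does not decrease on passing to a finite index subgroup, so it suffices to consider $H\in\mathcal H$. Let $H/N=\Z^d$ be its largest free abelian quotient. Then $N$ is normal in $G$. The homomorphism $P_Hb|_H$ induces a linear map $J:\R^d\to X$. Let $\beta$ be the cocycle of $Q=G/N$ from \eqref{E:Dom}. The quotient map $X\to X/Y$ intertwines $P_H$ and $P_{\Z^d}$. So Lemma \ref{L:Commute} gives $\|\beta(x^t)\|\le t\|Jx\|+o(t)$ for $x\in\Z^d$. We use \eqref{E:Dom} with $F=\{x^t\}$, let $t\to\infty$, and get
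\[\ell(x):=\lim_n|x^n|/n\le\|Jx\|.\]

Since $\Z^d$ has finite index in $Q$, the function $\ell$ dominates a norm on $\R^d$. So $J$ is injective. Taking shortest representatives of $x^n$ in $G$, we see that
\[Jx\in\ell(x)P_H\mathcal K\subset\|Jx\|P_H\mathcal K\quad\text{for all }x\in\Z^d.\]
So the compact set $P_H\mathcal K$ contains the unit ball of the $d$-dimensional space $J\R^d$. This ball contains a $\frac12$-separated set of $2^d$ points. Since $\|P_H\|\le1$, so does $\mathcal K$, and this bounds $d$ independently of $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main}(c)]
Suppose that $G$ is embeddable. We use Rosset's theorem \cite{Ros76}: in a finitely generated group of subexponential growth, a normal subgroup with solvable quotient is finitely generated.

By Lemma \ref{L:Rank}, we can choose a virtually abelian quotient $G/N$ of the largest possible rank $d$. Rosset's theorem, applied in a finite index subgroup, shows that $N$ is finitely generated. We claim that no finite index subgroup $N_0$ of $N$ maps onto $\Z$.

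Otherwise we may take $N_0$ characteristic in $N$. Let $N_0/N_1$ be its largest free abelian quotient. Then $N_1$ is normal in $G$, and it is finitely generated by Rosset's theorem. The group $G/N_1$ is virtually polycyclic, of Hirsch length greater than $d$. It has subexponential growth, so it is virtually nilpotent \cite{Wol68}. By Theorem \ref{T:Quot}(b) and Lemma \ref{L:Nilp} it is virtually abelian, contrary to the choice of $d$.

Under the second assumption of (c), the claim shows that $N$ is finite. Under the first it shows that $N$ is trivial, since a nontrivial finitely generated amenable left-orderable group maps onto $\Z$ \cite{Mor06}. In both cases $G$ is virtually abelian.
\end{proof}

Now we recall the definition of branch groups \cite{Gri00}. Let $Q$ act faithfully on a locally finite rooted tree in which every vertex has at least two children, and let the action be transitive on each level. For a vertex $v$, consider the subtree formed by $v$ and its descendants. Let $A_v$ consist of the elements fixing all vertices outside this subtree, and $B_v$ of those fixing all vertices in it. The group $Q$ is a {\it branch group} if, for some such action, the normal subgroup $R_n=\prod_{v\text{ on level }n}A_v$ has finite index for each $n$.

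The next proof was suggested by Green's theorem that finite transitive subsets of high-dimensional spheres have small width \cite{Gre20}, although it does not use that theorem.

\begin{proof}[Proof of Theorem \ref{T:Main}(d)]
Finite index subgroups of embeddable groups are embeddable. So we suppose that an embeddable group maps onto a branch group $Q$, and look for a contradiction.

The groups $A_v$ on level $n$ are conjugate and are direct factors of $R_n$. So they are infinite, finitely generated, and undistorted in $Q$. They also have finite abelianizations. Otherwise, for all large $n$ the group $R_n$, and hence each of its factors, would map onto $\Z$, contrary to Lemma \ref{L:Rank}.

Let $\beta:Q\to Z$ be a cocycle satisfying \eqref{E:Dom}, with representation $\pi$. The cocycle $P_{R_n}\beta$ is a homomorphism on $R_n$. So it vanishes on $R_n$ and is bounded on $Q$. Hence $P_\infty\beta$ is sublinear, where $P_\infty=\lim P_{R_n}$. Inequality \eqref{E:Dom} survives subtraction of a sublinear cocycle: we apply it to blocks of $t$ letters and let $t\to\infty$. Replacing $\beta$ by $(I-P_\infty)\beta$ and $Z$ by $\ker P_\infty$, we may assume that no $R_n$ fixes a nonzero vector.

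Put $E_v=P_{B_v}$. Let $I\subset J$ be sets of vertices on level $n$, and let $H=\prod_{w\in J\setminus I}A_w$. For $v\in I$ we have $H\subset B_v$, so $P_HE_v=E_vP_H=E_v$. For $v\in J\setminus I$, the two projections commute because $H$ normalizes $B_v$. The range of their product is fixed by $R_n$, so the product is $0$. It follows that changing signs in a sum $\sum_{v\in J}E_vz_v$, or in a sum of functionals $\sum_{v\in J}f_vE_v$, changes its norm by a factor of at most $2$.

Both $Z$ and $Z^*$ are regular, so they have nontrivial Rademacher type. Averaging over signs, we find $C<\infty$ and $\theta<1$ such that for every set $J$ of vertices on one level,
\begin{equation}\label{E:Type}
\Big\|\sum_{v\in J}E_vz_v\Big\|\le C|J|^\theta\max_{v\in J}\|E_vz_v\|,\qquad\sum_{v\in J}\|E_vz\|\le C|J|^\theta\|z\|.
\end{equation}
The second inequality is obtained by choosing $f_v$ to norm $E_vz$.

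Let $L=\max_{s\in S}\|\beta(s)\|$, which is positive by \eqref{E:Dom}, and fix $m\in\mathbb{N}$.

\begin{claim}\label{C:L1}
There are distinct vertices $v_1,\dots,v_m$ on one level such that
\[\sum_{i=1}^m\|E_{v_i}\beta(g)\|\le2L|g|\quad\text{for all }g\in Q.\]
\end{claim}

Call $v$ {\it heavy} if $\|E_v\beta(s)\|>L/m$ for some $s\in S$. If $w$ is a descendant of $v$, then $B_v\subset B_w$ and $E_w=E_wE_v$. So ancestors of heavy vertices are heavy. By \eqref{E:Type}, the number of heavy vertices on a level is bounded.

Call a vertex {\it persistent} if it has infinitely many heavy descendants. A persistent vertex has a persistent child. So the number of persistent vertices on a level is nondecreasing and bounded, and is constant from some level $n_0$ on. Thus a vertex of level $n_0$ has at most one persistent descendant on each later level.

Take a vertex $u$ on level $n_0$ and distinct descendants $u_1,\dots,u_m$ of $u$ on some level $n_1$. Choose $n_2>n_1$ so that every heavy vertex of level $n_2$ has a persistent ancestor on level $n_1$. Let $v_i$ be a descendant of $u_i$ on level $n_2$. For each $x\in Q$, at most one of the vertices $x^{-1}u_i$ is persistent, so at most one of the vertices $x^{-1}v_i$ is heavy. Hence
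\[\sum_i\|E_{v_i}\pi(x)\beta(s)\|=\sum_i\|E_{x^{-1}v_i}\beta(s)\|\le2L\quad\text{for }s\in S,\]
which proves the claim.
\medskip

Write $A_i=A_{v_i}$ and $\beta_i=E_{v_i}\beta$. The map $\beta_i$ is a cocycle of $A_1\times\dots\times A_m$. For $j\ne i$ its values are fixed by $A_j$, so it is a homomorphism on $A_j$ and vanishes there. Thus $\beta_i(x_1\cdots x_m)=\beta_i(x_i)$ whenever $x_j\in A_j$ for all $j$.

Let $S_i$ be a finite symmetric generating set of $A_i$ containing the identity. Put
\[\mu_i(t)=\max_{x\in S_i^t}\|\beta_i(x)\|,\qquad\lambda_i=\lim_t\mu_i(t)/t=\inf_t\mu_i(t)/t.\]
Since $A_i$ commutes with $B_{v_i}$, Lemma \ref{L:Commute} shows that $\beta-\beta_i$ is sublinear on $A_i$. On the other hand, $A_i$ is infinite and undistorted, so by \eqref{E:Dom} the cocycle $\beta$ is not sublinear on $A_i$. Hence $\lambda_i>0$.

For sufficiently large $\rho$ we can therefore choose $t_i$ so that
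\[\rho\le\lambda_it_i\le\mu_i(t_i)\le2\rho\quad\text{and}\quad\|\beta-\beta_i\|\le\rho/m\ \text{ on }F_i:=S_i^{t_i}.\]
Let $F=F_1\cdots F_m$. For $x=x_1\cdots x_m\in F$, the vector $\beta(x)=\sum_i\pi(x_1\cdots x_{i-1})\beta(x_i)$ is within $\rho$ of $\sum_i\beta_i(x_i)$. By \eqref{E:Type}, $\|\beta(x)\|\le(2Cm^\theta+1)\rho$.

For each $n$, the set $F^n=F_1^n\cdots F_m^n$ contains an element $g$ with $\|\beta_i(g)\|=\mu_i(nt_i)\ge n\rho$ for all $i$. Claim \ref{C:L1} and \eqref{E:Dom} give
\[mn\rho\le2L|g|\le2L(2Cm^\theta+1)n\rho+o(n).\]
So $m\le2L(2Cm^\theta+1)$. The constants $L$, $C$, and $\theta<1$ do not depend on $m$, and we get a contradiction for large $m$.
\end{proof}

\renewcommand{\refname}{7\quad References}
\end{document}
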